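\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Main Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\pL}{p_{\mathrm L}}
\newcommand{\pR}{p_{\mathrm R}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\up}{\mathrm{up}}
\newcommand{\cE}{\mathcal E}
\newcommand{\head}[1]{\par\vspace{2mm}\noindent{\bf #1.}\ }

\begin{document}

\title[Rigidity of circle diffeomorphisms with several breaks]{The rigidity dichotomy for circle diffeomorphisms with several breaks}
\author{Claude}
\date{Autonomous unpublished manuscript}

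\begin{abstract}
Ghazouani and Khanin conjectured that, for almost every decorated rotation number, circle diffeomorphisms with the same sizes of breaks are smoothly conjugate. We determine the sizes for which this is true. Call a break dominant if the logarithm of its size has the same sign as the sum of all these logarithms. With at most one dominant break, $\mathcal C^1$-rigidity holds for almost every rotation number, whatever the number, sizes and positions of the breaks. With two or more, almost every decorated rotation number is realised by a continuum of piecewise Moebius maps whose mutual conjugacies are singular, however small the breaks are.
\end{abstract}

\maketitle

\section{Introduction}

Rigidity theory asks when topologically conjugate systems have to be smoothly conjugate. In dimension one the usual approach is renormalisation: one shows that first return maps to small intervals remember only the combinatorics of a map and the type of its singularities. This has been achieved for circle diffeomorphisms \cite{Herman,KhaninSinai}, for critical circle maps \cite{dFdM} and for circle diffeomorphisms with one break.

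\head{Circle diffeomorphisms with breaks} A break is a point where the derivative jumps, and its size is the ratio of the right derivative to the left one. For one break the reference result is the following.

\begin{theorem}[Khanin--Koci\'c--Mazzeo \cite{KK,KKM}]
For almost every $\alpha$, any two $\mathcal C^r$ circle diffeomorphisms, $r>2$, with rotation number $\alpha$ and a single break of the same size are $\mathcal C^1$-conjugate.
\end{theorem}

With $d$ breaks of sizes $\mathbf c=(c_1,\dots,c_d)$, the combinatorial invariant is the \emph{decorated rotation number} $(\alpha,\boldsymbol\xi)$, where $\boldsymbol\xi$ records the positions of the breaks in the linear model. Ghazouani and Khanin \cite{GK} proved that renormalisations converge to a $2d$-dimensional family of piecewise Moebius maps, on which renormalisation preserves a symplectic form. Their theorem does not say whether the renormalisations of two combinatorially equivalent maps approach \emph{each other}. They conjectured \cite[Conjecture 1]{GK} that rigidity holds for almost every $(\alpha,\boldsymbol\xi)$.

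Two regimes were understood. When $\prod c_i=1$, rigidity was proved by Cunha and Smania \cite{CS} for bounded combinatorics, and by Berk and Trujillo \cite{BT} for $\mathcal C^3$ maps with typical combinatorics. Goncharuk, Gorbovickis and Yampolsky \cite{GGY} recently obtained hyperbolicity and $\mathcal C^{1+\epsilon}$-rigidity for rotation numbers of bounded type, well separated break orbits, and breaks which are small in terms of these data. In another direction, Teplinsky \cite{Teplinsky} extended to several breaks the duality used for one break.

\head{Dominant breaks} Assume $c_i\ne1$ for all $i$, and put
$$\sigma_i=\log c_i,\qquad K=\sigma_1+\dots+\sigma_d .$$
We call the $i$-th break \emph{dominant} if $K\sigma_i>0$. Let $a_1,a_2,\dots$ be the partial quotients of $\alpha$.

\begin{theorem*}
Let $d\ge1$ and $r>2$.
\begin{enumerate}
\item Suppose that at most one break is dominant and that $\sum_{j\le n}\sqrt{a_j}=O(n)$. Then for every $\boldsymbol\xi$, any two $\mathcal C^r$ circle diffeomorphisms with breaks $\mathbf c$ and decorated rotation number $(\alpha,\boldsymbol\xi)$ are $\mathcal C^1$-conjugate.
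\item Suppose that at least two breaks are dominant. There is $a_*=a_*(\mathbf c)$ with the following property. If $a_{n+1}\ge a_*$ for infinitely many $n$ with $(-1)^nK>0$, then for almost every $\boldsymbol\xi$ there is a continuum of piecewise Moebius maps with breaks $\mathbf c$ and decorated rotation number $(\alpha,\boldsymbol\xi)$, no two of which are $\mathcal C^1$-conjugate. The conjugacy matching the breaks of any two of them is singular.
\end{enumerate}
\end{theorem*}

\noindent Both conditions on $\alpha$ hold almost everywhere, by the ergodic theorem for the Gauss map. We deduce the following.

\begin{corollary*}
The conjecture of Ghazouani and Khanin, with $\mathcal C^1$ conjugacies, holds for $\mathbf c$ if and only if at most one break is dominant. In particular it fails whenever $d\ge2$ and all the $c_i$ are larger than $1$.
\end{corollary*}

\noindent The theorem also completes the convergence statement of \cite{GK}. In case (1), the $n$-th renormalisations of the two maps are conjugate by maps which tend to the identity in the $\mathcal C^1$ topology. For the maps of case (2), these rescaled conjugacies do not even tend to the identity uniformly.

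\head{Ideas of the proof} At small scales the nonlinearity of a map is distributed like Lebesgue measure, and Lebesgue measure is in turn determined by the nonlinearity. When a partial quotient is large, this feedback concentrates the measure on one of the arcs between breaks. Two dominant breaks leave two possible arcs, and a degree argument lets us choose between them independently at infinitely many scales.

With one dominant break, the branches of the renormalisations are concave. We use this to build a quantity, made of relative entropies and an explicit correction, which increases under Rauzy induction. This follows the principle of Wojtkowski's monotone forms \cite{Wojtkowski}. The entropy inequality behind it was suggested by the Brascamp--Lieb inequality \cite{BL} and by the variational problem for Mallows permutations \cite{Starr,SW}. The description of piecewise Moebius maps by singular de Sitter tori, studied by Mion-Mouton \cite{MM}, served as a guide. No result from these papers is used.

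\section{Circle diffeomorphisms with breaks}

\noindent This section fixes notation and collects the distortion estimates we need.

\begin{definition}
A $\mathcal C^r$ circle diffeomorphism with breaks $\mathbf c$ is an orientation-preserving homeomorphism $f$ of $\mathbb R/\mathbb Z$, with cyclically ordered points $p_1,\dots,p_d$, such that $f$ is a $\mathcal C^r$ diffeomorphism on each closed arc between consecutive points and $Df(p_i^+)/Df(p_i^-)=c_i$.
\end{definition}

\head{The linear coordinate} Let the rotation number $\alpha$ be irrational. By Denjoy's theorem, a unique homeomorphism conjugates $f$ to $R:\xi\mapsto\xi+\alpha$ and sends $p_1$ to $0$. The images $\xi_i$ of the $p_i$ form $\boldsymbol\xi$. If two maps have the same $(\alpha,\boldsymbol\xi)$, \emph{the} conjugacy between them is the one which is the identity in the coordinate $\xi$.

In this coordinate, Lebesgue measure becomes a non-atomic probability measure $m$, and $\log Df$ becomes a function $\varphi$ of total variation $V<\infty$, which we take right-continuous. With $S_k\varphi=\sum_{0\le j<k}\varphi\circ R^j$ we have
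\begin{equation}\label{conf}
m(R^kE)=\int_Ee^{S_k\varphi}\,dm,\qquad\int\varphi\,d\xi=0 .
\end{equation}
We call $e^{S_j\varphi(\xi)}$ the \emph{weight} of the time $j$, and put $H_k(\xi)=\sum_{j=1}^ke^{S_j\varphi(\xi)}$.

Let $q_n$ be the denominators of the convergents of $\alpha$, and let $\theta_n\equiv q_n\alpha$ be the signed errors, of sign $(-1)^n$. Replacing $f$ by $f^{-1}$ changes the signs of $\alpha$, of the $\theta_n$ and of the $\sigma_i$, and preserves $\boldsymbol\xi$. \textbf{We may therefore assume that $K\ge0$.}

\head{Distortion bounds} The letters $C,c>0$ and $\lambda<1$ denote constants which may change from line to line, and $x\asymp y$ means $c\le x/y\le C$. In this section they depend only on $V$.
\begin{itemize}
\item[(D1)] $|S_{q_n}\varphi|\le V$. This is the Denjoy--Koksma inequality \cite[VI.3]{Herman}.
\item[(D2)] If the intervals $R^jI$, $0\le j<k$, cover each point at most $\ell$ times, then $S_j\varphi$ has variation at most $\ell V$ on $I$ for $j\le k$. One can take $\ell=1$ if $|I|\le|\theta_n|$ and $k\le q_{n+1}$.
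\item[(D3)] If $I'\subset I$, $|I'|\le|\theta_{n+L}|$ and $|I|\ge|\theta_n|$, then $m(I')\le C\lambda^Lm(I)$. Likewise, a time segment of length at most $q_n$ carries at most a proportion $C\lambda^L$ of the weight of any segment of length at least $q_{n+L}$ containing it.
\end{itemize}
For (D3), note that an interval of length at most $|\theta_k|$ and its translate by $\pm\theta_k$ have comparable measures by (D1), and lie in an interval of length at most $|\theta_{k-2}|$. One then iterates. Time segments are translated by $\pm q_k$ in the same way.

\head{Equidistribution} The next lemma is a form of the mixing property used by Sinai and Khanin \cite{KhaninSinai}. We include a proof because we need it for all $\alpha$.

\begin{lemma}\label{mix}
Let $\varphi$ have variation at most $V$, and let $m$ be a non-atomic probability measure satisfying \eqref{conf}. If $\int\psi\,dm=0$, $q\ge q_n$ and $j\le q$, then for all $\xi$
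$$\Big|\sum_{i=1}^j\psi(R^i\xi)e^{S_i\varphi(\xi)}\Big|\le C\lambda^n\Var(\psi)\,H_q(\xi).$$
In particular $m$ is determined by $\varphi$.
\end{lemma}

\begin{proof}
We first claim that for $\phi\ge0$ and $q\ge q_n$,
\begin{equation}\label{minor}
\sum_{i=1}^q\phi(R^i\xi)e^{S_i\varphi(\xi)}\ge\Big(c\int\phi\,dm-C\lambda^n\Var\phi\Big)H_q(\xi).
\end{equation}
Cut $[1,q]$ into blocks of length between $q_{n-2}+q_{n-1}$ and twice that number. Along a block, the images of an interval of length $|\theta_{n-2}|$ with endpoint $\xi$ cover the circle between one and four times. By (D2) their measures are comparable to the normalised weights, and by (D3) they are at most $C\lambda^n$. This gives \eqref{minor}.

Let $J_k$ be the interval with endpoints $\theta_{k-1}$ and $\theta_k$. The first return map to $J_k$ is a rotation once the endpoints are glued. The return sum of $\varphi$ has variation at most $5V$. Hence \eqref{minor} applies to this induced system with uniform constants.

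Let $h_k(\xi)$ be the total weight of the times from $1$ to the return time of $\xi\in J_k$. Let $\psi_k(\xi)$ be the weighted mean of $\psi$ over these times, so that $\int_{J_k}\psi_kh_k\,dm=0$. By (D1) and (D2), the longer of the two halves of $J_k\setminus\{0\}$ carries a definite proportion of $m(J_k)$, and $h_k\asymp\sup h_k$ on it. Thus $\sup h_k$ and $\Var h_k$ are at most $C$ times the mean of $h_k$.

Let $O_k$ and $V_k$ be the oscillation and the variation of $\psi_k$. The value $\psi_{k+L}(\xi)$ is an average of values of $\psi_k$ along the induced orbit of $\xi$. Applying \eqref{minor} to $(\psi_k-\inf\psi_k)h_k$ and to $(\sup\psi_k-\psi_k)h_k$, we get
$$O_{k+L}\le(1-c)O_k+C\lambda^L(O_k+V_k).$$
The coefficients of the average are at most $C\lambda^L$ by (D3), and their logarithms have bounded variation on each half of $J_{k+L}$ by (D2). The intervals on which $\psi_k$ is evaluated are disjoint. Therefore
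$$V_{k+L}\le C\lambda^LV_k+CO_k .$$
The same computation gives $O_k+V_k\le C\Var\psi$ for all $k$. For a small $\gamma>0$ and a large fixed $L$, the quantity $O_k+\gamma V_k$ is multiplied by at most $1-c/2$ when $k$ increases by $L$. So $|\psi_k|\le C\lambda^k\Var\psi$.

Finally, cut $[1,j]$ into complete returns to $J_{\lfloor n/2\rfloor}$ and at most two remaining pieces, and bound the latter by (D3).
\end{proof}

\section{Non-rigidity for two dominant breaks}

\noindent In this section $K>0$ and at least two of the $\sigma_i$ are positive. Constants depend only on $\mathbf c$.

\subsection{A family of piecewise Moebius maps}
Let $\Delta=\{0=p_1\le p_2\le\dots\le p_d\le1\}$. For $\mathbf p\in\Delta$, let $g_{\mathbf p}$ be the homeomorphism of $[0,1]$ with
$$\log Dg_{\mathbf p}(x)=\mathrm{const}-2\log\big(1+(e^{K/2}-1)x\big)+\sum_{i\ge2}\sigma_i\mathbf 1_{[p_i,1]}(x).$$
It is piecewise Moebius. For $\mathbf p$ in the interior of $\Delta$ it defines a circle map with breaks $\mathbf c$.

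The rotation number of $g_{\mathbf p}+t$ is strictly increasing in $t$ at irrational values \cite[III.4]{Herman}. So there is a unique $f_{\mathbf p}=g_{\mathbf p}+t$ with rotation number $\alpha$, and it depends continuously on $\mathbf p$. By unique ergodicity, so does its linear coordinate. The positions of the breaks define a continuous map $\Xi:\Delta\to\Delta$ which preserves each face. Hence $\Xi$ has degree $1$ at every interior point.

\subsection{The geometry of a large partial quotient}
Let $n$ be even, and write $q=q_n$, $\theta=\theta_n>0$ and $h=q\theta<1/a_{n+1}$. Put $\pi(\xi)=q\xi \bmod 1$. For a map $f_{\mathbf p}$, define
$$s_i=\pi(\xi_i),\qquad\mu=\pi_*m,\qquad\Phi(\pi\xi)=\sum_{j=0}^{q-1}\varphi(\xi+j/q).$$
Then $\Phi$ has mean zero, $|\Phi|\le V$, and
$$d\Phi=\sum_i\sigma_i\delta_{s_i}-\nu,$$
where $\nu\asymp\mu$ is a positive measure of mass $K$. Let $F$ be a primitive of $\Phi$. A \emph{step} is an arc of length $h$. Since $R^q$ projects to the rotation by $h$, adjacent or overlapping steps have comparable $\mu$-measures.

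\begin{lemma}\label{profile}
\begin{enumerate}
\item[(a)] For all $s,s'$ we have $\mu[s,s+h]/\mu[s',s'+h]\asymp\exp\big((F(s)-F(s'))/h\big)$.
\item[(b)] Let $(s,s')$ be an arc longer than $2h$ containing no $s_i$. If
$$\rho:=\frac{\mu[s,s+h]+\mu[s'-h,s']}{\mu[s,s']}\le\frac12,$$
then $|\Phi(s^+)+\Phi(s'^-)|\le C\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j<q$, the rotation $R^j$ exceeds a multiple of $1/q$ by less than $\theta$, and these multiples are distinct modulo $1$.

(a) Let $kh\le1$ and $\pi(\xi)=s$. Cut $\pi^{-1}[s,s+kh)$ into $kq$ intervals of length $\theta$. Each contains exactly one of the points $R^i\xi$, $0\le i<kq$. Comparing a Riemann sum with its integral gives
$$\big|S_{kq}\varphi(\xi)-\big(F(s+kh)-F(s)\big)/h\big|\le V .$$
The claim follows from \eqref{conf}, since $F/h$ varies by at most $V$ on a step.

(b) Among the $q$ lifts $[\xi,\xi']$ of $[s,s']$, choose one for which the ratio analogous to $\rho$ is at most $\rho$. The first $q$ iterates of $(\xi,\xi'-\theta)$ avoid the breaks, so $f^q$ is a Moebius map on this interval. The product of the derivatives of a Moebius map at two points is the square of its mean slope between them. Hence
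$$S_q\varphi(\xi)+S_q\varphi(\xi'-\theta)=2\log\frac{m[\xi+\theta,\xi']}{m[\xi,\xi'-\theta]}=O(\rho).$$
The two terms on the left differ from $\Phi(s^+)$ and $\Phi(s'^-)$ by at most the $\nu$-measures of the two end steps, which are $O(\rho)$.
\end{proof}

\head{The model configuration} We divide the breaks into three clusters, and denote by $\Sigma_1,\Sigma_2,\Sigma_3$ the corresponding sums of the $\sigma_i$.

\emph{Case I.} If the breaks can be split into two clusters with $\Sigma_1,\Sigma_2>0$, we do so. The third cluster is empty, and we put $\ell_0=1/2$.

\emph{Case II.} Otherwise, the first cluster is one dominant break, the second consists of the other dominant breaks, and the third of the remaining breaks. Since Case I fails, $\Sigma_1+\Sigma_3\le0$ and $\Sigma_2+\Sigma_3\le0$. Thus $\Sigma_1,\Sigma_2\ge K$. We put $\ell_0=K/(8V)\le1/8$.

Let $\mathbf s(\ell)$ be the configuration $(s_i)$ in which the three clusters sit at $0$, $\ell$ and $\ell/2$ respectively. Configurations are always rotated so that $s_1=0$. For a configuration near $\mathbf s(\ell)$, let $A$ be the open arc going from the first cluster to the second, and $B$ the open arc going from the second to the first. The third cluster lies in $A$.

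Given a configuration $\delta_0$-close to $\mathbf s(\ell_0)$, we define two paths $\gamma_A$ and $\gamma_B$ starting from it. Both first move linearly to $\mathbf s(\ell_0)$. Then $\gamma_A$ increases $\ell$ to $1-h$, whereas $\gamma_B$ decreases $\ell$ to $h$.

\begin{lemma}\label{isol}
There are $\delta_0,h_0>0$ such that the following holds for $h<h_0$ and $\Gamma\in\{A,B\}$. If the configuration of $f_{\mathbf p}$ lies on $\gamma_\Gamma$, then $\mu(\Gamma^c)\ne\sqrt h$. If it is the final point of $\gamma_\Gamma$, then $\mu(\Gamma^c)<\sqrt h$.
\end{lemma}

\begin{proof}
At the final point $\Gamma^c$ is a single step, and $F$ is concave on $\Gamma$. By Lemma \ref{profile}(a), every step has measure at least $c\mu(\Gamma^c)$. So $\mu(\Gamma^c)\le Ch<\sqrt h$.

Suppose that the first claim fails along a sequence with $\delta_0,h\to0$. After extraction, $\Gamma$ is always the same letter, the configurations converge, $F\to F_\infty$ uniformly, $\nu\to\nu_\infty$ weakly, and the value of $\Phi$ at the start of $\Gamma$ tends to some $b$. We make two observations.

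\begin{itemize}
\item[(i)] Some step meeting $\Gamma^c$ has measure at least $h^{3/2}/2$. By Lemma \ref{profile}(a), $F_\infty$ attains its maximum on the limit of $\Gamma^c$.
\item[(ii)] Let $s$ be an interior point of the limit of $\Gamma$ which precedes any cluster in $\Gamma$ and is not an atom of $\nu_\infty$. Then $F_\infty'(s)=\pm b$. Indeed, if the $\nu$-measure of the part of $\Gamma$ before $s$ tends to $0$, the value is $b$. Otherwise Lemma \ref{profile}(b) gives $-b$. This lemma applies because each end step of $\Gamma$ is adjacent to a step in $\Gamma^c$, and so has measure $O(\sqrt h)$.
\end{itemize}

Assume first that $\Gamma$ contains no cluster. Then $\Phi$ drops by $K+o(1)$ along $\Gamma$, and Lemma \ref{profile}(b) applied to $\Gamma$ gives $b=K/2$. By (ii), $F_\infty$ rises with slope $K/2$ over a length $\ell_1$ and then falls with slope $-K/2$ over a length $\ell_2$, where $\ell_1+\ell_2=|\Gamma|$.

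In Case I, the complementary arc is no longer than $\Gamma$, and $F_\infty$ is affine on it with slope of modulus $|\Sigma_1-\Sigma_2|/2<K/2$. Since $F_\infty$ is periodic, $|\ell_1-\ell_2|<|\Gamma|$. So $\ell_1,\ell_2>0$, contradicting (i).

In Case II we have $\Gamma=B$, and $F_\infty$ varies by at most $V\ell_0$ on the complementary arc. The peak exceeds both end values by at least $K(1-\ell_0)/4-V\ell_0/2>V\ell_0$. This again contradicts (i).

It remains to treat $\Gamma=A$ in Case II. The function $\Phi$ varies by $O(\sqrt h)$ on $B$, and tends there to $b_0=b-\Sigma_1$. We may assume $b_0\ge0$, the other case being the mirror image. By (i), $F_\infty$ is maximal at the start of $A$, so $F'_\infty\le0$ just after it. Since $b\ge\Sigma_1\ge K$, observation (ii) shows that this slope is $-b$. Then $\nu$ has mass at least $2b-o(1)>K$, which is absurd.
\end{proof}

\subsection{Proof of the second part of the Main Theorem}
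Choose $a_*>1/h_0$; it will be increased once below. Call $n$ \emph{good} for $\boldsymbol\xi$ if $n$ is even, $a_{n+1}\ge a_*$, and $(q_n\xi_i)_i$ is $\delta_0$-close to $\mathbf s(\ell_0)$. By Weyl's theorem, the multiples of almost every vector along a given increasing sequence of integers are equidistributed. Hence almost every $\boldsymbol\xi$ has infinitely many good $n$. Fix such a $\boldsymbol\xi$ in the interior of $\Delta$.

Call an open subset $U$ of the interior of $\Delta$ \emph{essential} if $\boldsymbol\xi\notin\Xi(\partial U)$ and $\deg(\Xi,U,\boldsymbol\xi)\ne0$. The interior of $\Delta$ is essential. Let $U$ be essential and let $n$ be good.

The path $\gamma_\Gamma$ lifts to a path $\boldsymbol\xi(t)$, $t\in[0,1]$, starting at $\boldsymbol\xi$ and of diameter $O(1/q_n)$. For large $n$ it avoids $\Xi(\partial U)$. Let $\Gamma_t$ be the arc $\Gamma$ of the configuration $\gamma_\Gamma(t)$, and put
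$$U_\Gamma^t=\{\mathbf p\in U:\ \mu_{\mathbf p}(\Gamma_t^c)<\sqrt h\}.$$
The function $\mu_{\mathbf p}(\Gamma_t^c)$ is continuous in $(\mathbf p,t)$. By Lemma \ref{isol} and homotopy invariance, $\deg(\Xi,U^t_\Gamma,\boldsymbol\xi(t))$ is defined and independent of $t$. At $t=1$, all preimages of $\boldsymbol\xi(1)$ in $U$ lie in $U_\Gamma^1$, so this degree equals $\deg(\Xi,U,\boldsymbol\xi)$. Thus $U^0_A$ and $U_B^0$ are both essential.

We repeat this construction, using at the $k$-th stage the same good $n_k$ for all the sets already built. By compactness, every sequence $(\Gamma_k)\in\{A,B\}^{\mathbb N}$ yields a map $f_{\mathbf p}$ with $\Xi(\mathbf p)=\boldsymbol\xi$ and with $\mu(\Gamma_k^c)\le\sqrt h$ at level $n_k$, for all $k$. There is a continuum of sequences any two of which differ infinitely often. Let $f$ and $g$ come from two of them.

Consider a level $n$ at which $f$ has chosen $A$ and $g$ has chosen $B$. Let $I$ be any interval of length $|\theta_{n-1}|+|\theta_n|$, for instance the renormalisation interval $J_n$. Its first $q$ iterates cover the circle. It meets at most three components $J$ of $\pi^{-1}(A^c)$. For each of them (D1) and (D2) give
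$$\frac{m^f(J)}{m^f(I)}\le C\,\frac{\sum_{j<q}m^f(R^jJ)}{\sum_{j<q}m^f(R^jI)}\le C\mu^f(A^c)\le C\sqrt h .$$
The same holds for $g$ and $B$. If $a_*$ is large enough, the set $I\cap\pi^{-1}(A)$, a union of at most three intervals, occupies more than $2/3$ of $I$ for $m^f$ and less than $1/3$ for $m^g$.

Consequently the rescaled conjugacies do not tend uniformly to the identity. Moreover, the conjugacy has a finite non-zero derivative at no point. Being monotone, it is singular.

Finally, any $\mathcal C^1$ conjugacy sends breaks to breaks, and in the linear coordinate it is a rotation preserving $\{\xi_i\}$. For almost every $\boldsymbol\xi$ only the identity does so. \qed

\section{Rauzy induction and a monotone quantity}

\noindent From now on $f$ and $g$ are as in the first part of the Main Theorem, and constants may depend on $f$, $g$ and $\alpha$. We write $\delta u=u^g-u^f$. Quantities without a superscript refer to $f$, and every statement has a twin obtained by exchanging $f$ and $g$. If $K>0$, we label the breaks so that the dominant one is at $\xi_1=0$. Note that $\delta\varphi$ is continuous.

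\subsection{Nonlinearity and mass}
Fix a large even integer $N$. We consider only levels $n$ between $N/2$ and $2N$. A quantity is \emph{negligible} if it is $O(\lambda^N)$ for some $\lambda<1$. Since $a_n=O(N^2)$, factors $a_n$ do not affect this notion.

The function $(D\log Df/Df)\circ f^{-1}$ is piecewise H\"older and has Lebesgue integral $-K$. We approximate it by step functions and apply Lemma \ref{mix}. This gives a negligible $\varepsilon$ such that, for $j\le q$ and $q\ge q_{N/2-1}$, the non-atomic part of the measure $dS_j\varphi$ is
\begin{equation}\label{nonlin}
\big(-KH_j+O(\varepsilon)H_q\big)\,dm .
\end{equation}
By (D3) we may also assume that each term of $H_q$ is at most $\varepsilon H_q$.

Put $\kappa=(1-C_0\varepsilon)K/2$, where $C_0$ is a large constant. Let $\chi$ be the function with $d\chi=\kappa\,d(m^g-m^f)$ and $\int\chi\,d\xi=0$, and let $Z_k=\sum_{j=1}^k\chi\circ R^j$. Then $dZ_k=\delta(\kappa H_k\,dm)$. By Denjoy--Koksma, $Z_{q_n}$ is bounded.

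\begin{lemma}\label{err}
The function $\delta S_{q_n}\varphi+2Z_{q_n}$ is uniformly negligible. The same is therefore true with $q_n$ replaced by $q_{n-1}+iq_n$, for $0\le i\le a_{n+1}$.
\end{lemma}

\begin{proof}
Let $\omega=\delta\varphi+2\chi\circ R$, a continuous function of mean zero. By \eqref{nonlin}, $S_j\omega$ has variation $O(\varepsilon)$ on intervals of length $|\theta_n|$, for all $j\le2q_{n+1}$. Now
$$S_{q_n}\omega(R^j\xi)-S_{q_n}\omega(\xi)=S_j\omega(\xi+\theta_n)-S_j\omega(\xi),$$
and the first $2q_{n+1}$ iterates of such an interval cover the circle. So $S_{q_n}\omega$ has oscillation $O(\varepsilon)$ and mean zero.
\end{proof}

If $K=0$ then $\chi=0$, and one can go directly to Subsection \ref{end}. We assume $K>0$ until then.

\subsection{Elementary steps}
We use Rauzy induction on two intervals, centred at the dominant break. A \emph{state} consists of intervals $I_-=(-u,0)$ and $I_+=(0,v)$ with return times $r_-$ and $r_+$, where $r_-\alpha\equiv v$ and $r_+\alpha\equiv-u$. Put $r_0=r_-+r_+$.

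\begin{itemize}
\item If $v>u$, the step has \emph{type I}. The tower over $(v-u,v)$ is stacked on the tower over $I_-$, and $r_-$ becomes $r_0$.
\item If $u>v$, the step has \emph{type II}. The tower over $(-u,v-u)$ is stacked on the tower over $I_+$, and $r_+$ becomes $r_0$.
\end{itemize}
The state of \emph{level} $n$ is the one with $\{r_-,r_+\}=\{q_{n-1},q_n\}$. Level $n+1$ is reached from it by a \emph{run} of $a_{n+1}$ steps, of type I if $n$ is odd and of type II if $n$ is even.

Primes refer to the state after a step, and $r_1=r_0'$. Put $y(r)=H_r(0)$ and $z(r)=Z_r(0)$, and write $y_i=y(r_i)$, $z_i=z(r_i)$. Set
$$A=y_0-y_-,\qquad B=y_0-y_+,\qquad D=z_0-z_+-z_- .$$
The \emph{tower measures} are $\mu_\pm=\kappa H_{r_\pm}m$ on $I_\pm$. Their masses add up to $\kappa$. Let $W_\pm$ be the distribution function of $\delta\mu_\pm$, vanishing at the left end of $I_\pm$. Then
\begin{equation}\label{ZW}
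Z_{r_+}=z_++W_+,\qquad Z_{r_-}=z_0-z_++W_-,\qquad\delta\mu_+(I_+)=D=-\delta\mu_-(I_-).
\end{equation}

In a given step, let $I$ be the interval which receives the stack and $r$ its old return time. The new tower measure on $I$ is $\mu'=\mu^\lo+\mu^\up$, the sum of the contributions of the lower and upper towers. The upper proportion is $p=d\mu^\up/d\mu'=1-H_r/H_{r_0}$. Let $\pL,\pR$ be its values at the two ends of $I$. Let $X,Y$ be the distribution functions of $\delta\mu^\lo,\delta\mu^\up$, with final values $\bar X,\bar Y$. On $I$ we have $Z_r=z_*+X$ for a constant $z_*$. These data are as follows:
\begin{equation}\label{table}
\begin{array}{c|ccccc}
&\pL&\pR&\bar X&\bar Y&z_*\\\hline
\text{I}&(y_1-y_0)/(y_1-y_+)&A/y_0&-D&D-D'&z_0-z_+\\
\text{II}&B/y_0&(y_1-y_0)/(y_1-y_-)&D&D'-D&z_+
\end{array}
\end{equation}

The next lemma is the only place where the hypothesis on the signs of the breaks is used.

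\begin{lemma}\label{conc}
On $I$, including its right endpoint, $d\log\frac p{1-p}\le-d\mu'$. Moreover, on $I_\pm$, the function $\delta\log H_{r_\pm}+W_\pm$ is the sum of a step function with at most $d$ jumps and a function of negligible variation.
\end{lemma}

\begin{proof}
The non-atomic part of $d\log\frac p{1-p}$ is a weighted mean of the measures $d(S_j\varphi-S_i\varphi)$ over $i\le r<j\le r_0$. The weighted mean of $H_j-H_i$ is $(\frac12+O(\varepsilon))H_{r_0}$. By \eqref{nonlin}, this part equals $-(\frac K2+O(\varepsilon))H_{r_0}\,dm$, which is at most $-d\mu'$ if $C_0$ is large.

The floors of the tower do not contain $0$ in their interior, so all the jumps come from breaks with $\sigma_i<0$. Such a jump lowers all the weights after some time by a common factor, and thus cannot increase $p$. At the right endpoint of $I_-$, the dominant break multiplies all the weights by the same number and does not affect $p$.

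The same averaging shows that the non-atomic part of $d\log H_{r_\pm}$ is $-(1+O(\varepsilon))\,d\mu_\pm$. The jumps occur at the preimages of the breaks, which are the same for $f$ and $g$.
\end{proof}

\subsection{An entropy inequality}
Let $\KL(p|\hat p)=p\log\frac p{\hat p}+(1-p)\log\frac{1-p}{1-\hat p}$. For $0<p<1$ and $\hat p=pe^v<1$, define
$$\Psi_p(v)=-\int_0^v\log\frac{1-pe^s}{1-p}\,ds .$$
Differentiation gives the following properties.
\begin{itemize}
\item[(P1)] $\partial_p\Psi_p(v)=\KL(p|\hat p)/(p(1-p))\ge0$.
\item[(P2)] $\Psi_p$ is convex, and $\Psi_p(v)\ge p(e^v-1-v)\ge(\hat p-p)^2/2$.
\item[(P3)] If $pe^\beta+(1-p)e^\tau=1$, then $\Psi_p(\beta)+\Psi_{1-p}(\tau)=-\beta\tau$.
\item[(P4)] If $p$ and $v$ vary with $\hat p$ fixed, then $d\Psi_p(v)=v\,d\log(1-p)$.
\end{itemize}
To each step we associate the number
$$E=\int_I\KL(p^g|p^f)\,d\mu'^{\,g}+\int_IX\,dY .$$

\begin{lemma}\label{entropy}
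We have
\begin{equation}\label{dom}
\pR e^{-\bar X}<\pL,\qquad(1-\pL)e^{-\bar Y}<1-\pR .
\end{equation}
For every $\beta$ with $\pL e^\beta<1$,
\begin{equation}\label{iso}
E\ge\beta\bar Y-\Psi_{\pL}(\beta)+\Psi_{\pR}(\beta-\bar X).
\end{equation}
Finally, $E\ge X(\xi)(\bar Y-Y(\xi))$ for all $\xi\in\bar I$. In particular $E\ge0$.
\end{lemma}

\begin{proof}
Lemma \ref{conc} gives $d\log p\le-d\mu^\lo$ and $d\log(1-p)\ge d\mu^\up$. Since the measures of $g$ are positive, \eqref{dom} follows. For the same reason $\hat p:=pe^{\beta-X}\le\pL e^\beta<1$ throughout $I$.

Put $\Lambda=\log\frac{1-\hat p}{1-p}$. By (P1) and Lemma \ref{conc}, the following inequality of measures holds:
\begin{align*}
d\big[\Psi_p(\beta-X)\big]&\le\Lambda\,dX-\KL(p|\hat p)\,d\mu'^{\,f}\\
&=\Lambda\,d\mu^{\lo,g}+(\beta-X)\,d\mu^{\up,g}-(\beta-X)\,dY\\
&=\big(\KL(p^g|p^f)-\KL(p^g|\hat p)\big)\,d\mu'^{\,g}-(\beta-X)\,dY .
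\end{align*}
Integration gives \eqref{iso}.

The same argument with $\beta=0$ applies on each of the two sides of $\xi$, with $X$ and $Y$ measured from the left end of that side. It shows that the two analogues of $E$ are non-negative. Their sum is $E-X(\xi)(\bar Y-Y(\xi))$.
\end{proof}

\subsection{The correction term}
For each state, define
$$G(\tau)=(z_0-z_+)(z_0-z_-)-\tau(z_0+z_+-z_-)+\Psi_{y_+/y_0}(\tau)+\Psi_{A/y_0}(D-\tau).$$
Call $\tau$ \emph{admissible} if $(y_+/y_0)e^\tau<1$ and $(A/y_0)e^{D-\tau}<1$.

\head{A Moebius symmetry} For real $t$ such that the numbers $w_i=1+ty_i$ are positive, put
$$\tilde y_i=y_i/w_i,\qquad\tilde z_i=z_i-\log w_i .$$
We recompute $A$, $B$, $D$ and the entries of \eqref{table} from these numbers. We transform $\beta$, $\tau$ and $\tau'$ so that $\pL e^\beta$, $(y_+/y_0)e^\tau$ and $(y'_+/y'_0)e^{\tau'}$ are unchanged. Since $\tilde y_i-\tilde y_j=(y_i-y_j)/(w_iw_j)$, the quantities
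$$\pR e^{-\bar X}/\pL,\qquad(1-\pL)e^{-\bar Y}/(1-\pR),\qquad(A/y_0)e^{D-\tau},\qquad z_0-z_+-\tau$$
are unchanged as well. So \eqref{dom} and admissibility are preserved. For admissible $\tau$ there is a unique $t>-1/y_0$ with $\tilde\tau=0$, given by $w_0/w_+=e^\tau$. We call it the \emph{gauge} of $\tau$.

\begin{lemma}\label{step}
For every admissible $\tau'$ of the new state there is an admissible $\tau$ of the old state such that
$$E+z_*\bar Y+G'(\tau')-G(\tau)\ge\mathfrak r\ge0 .$$
Here, in the gauge of $\tau'$ and with $s=\tilde z_1-\tilde z_0$,
\begin{align*}
\mathfrak r&=s^2+\Psi_{1-\tilde y_0/\tilde y_1}(\tilde D')&&\text{in type I},\\
\mathfrak r&=s^2+\Psi_{\tilde p_{\mathrm R}}(\tilde\beta-\tilde D)+\big[\Psi_{1-\tilde y_-/\tilde y_1}(\tilde D')-\Psi_{1-\tilde y_-/\tilde y_0}(\tilde D')\big]&&\text{in type II}.
\end{align*}
In type I, $\tau$ and $\tau'$ have the same gauge. In type II, $\pL e^\beta+(1-\pL)e^\tau=1$ and $z_0-z_+-\tau=z_0'-z_+'-\tau'=s$.
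\end{lemma}

\begin{proof}
Let $\mathcal I$ be the right-hand side of \eqref{iso} plus $z_*\bar Y$. We claim that $\mathcal I+G'(\tau')-G(\tau)$ is invariant under the symmetry.

The symmetry is the flow of $\dot y_i=-y_i^2$, $\dot z_i=-y_i$. By (P4), the derivative of the right-hand side of \eqref{iso} is
$$-\bar Y\,\tfrac d{dt}\log\pL-\bar X\,\tfrac d{dt}\log(1-\pR).$$
This equals $B\bar Y+AD$ in type I and $y_+\bar Y-B'D$ in type II. The derivative of $z_*\bar Y$ is $-B\bar Y+z_*(A'-A)$ in type I and $-y_+\bar Y-z_*(B'-B)$ in type II. In both cases $\dot{\mathcal I}=\varpi'-\varpi$, where $\varpi=z_-A-z_+B$. Since $\dot\tau=-B$, (P4) also gives
\begin{align*}
\dot G={}&-B(z_0-z_-)-A(z_0-z_+)+B(z_0+z_+-z_-)\\
&+\tau(A+y_+)-\tau y_++(D-\tau)A=-\varpi .
\end{align*}
This proves the claim. By \eqref{iso} it is enough to compute $\mathcal I+G'(0)-G(\tau)$ in the gauge of $\tau'$, and we drop the tildes.

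In type I, take $\beta=\tau=0$, which is admissible by \eqref{dom}. The term $\Psi_{\pR}(D)$ cancels against $\Psi_{A/y_0}(D)$. The quadratic terms are
$$(z_0-z_+)(D-D')+(z_1-z_+)(z_1-z_0)-(z_0-z_+)(z_0-z_-)=s^2 .$$

In type II, take $\tau=-\bar Y$, so that $D-\tau=D'$. It is admissible by \eqref{dom} and because $A/y_0<A'/y_1$. Define $\beta$ as in the statement. By (P3), $\beta\bar Y-\Psi_{\pL}(\beta)$ cancels against $\Psi_{y_+/y_0}(\tau)$. Since $s=z_0-z_++\bar Y$, the quadratic terms are
$$z_+\bar Y+s(z_1-z_-)-(z_0-z_+)(z_0-z_-)-\bar Y(z_0+z_+-z_-)=s^2 .$$
The bracket in $\mathfrak r$ is non-negative by (P1).
\end{proof}

Before a step of type I, $\tau=0$ is admissible by \eqref{dom}. Hence every state has admissible values, by Lemma \ref{step}. The convex function $G$ has infinite slope at both ends of its interval of definition, so it attains a minimum $G_*$. The twin $G_*^g$ is built from $y^g$ and $-z$. For each state we put
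$$Q^0=-\sum_\pm\int_{I_\pm}\delta\log H_{r_\pm}\,dW_\pm,\qquad Q=Q^0+G^f_*+G^g_* .$$

On $I$, the new height $H_{r_0}$ equals the lower height divided by $1-p$. It also equals the upper height multiplied by $e^{S_r\varphi}/p$. So a step increases $Q^0$ by
$$\int\delta\log(1-p)\,dX+\int\delta\log p\,dY-\int\delta S_r\varphi\,dY .$$
The first two integrals add up to the sum of the relative entropies in $E^f$ and $E^g$. By Lemma \ref{err}, we obtain
\begin{equation}\label{incr}
Q^{0\prime}-Q^0=E^f+E^g+2z_*\bar Y+\text{negligible}.
\end{equation}

We add to $Q$ a negligible constant times the number of steps performed since level $N/2$, so as to absorb these errors. Lemma \ref{step} then gives the following.

\begin{proposition}\label{mono}
$Q$ is non-decreasing. More precisely, take the minimiser of $G$ at some state and propagate it backwards by Lemma \ref{step} to an earlier state. Then the sum of the remainders $\mathfrak r$ is at most the increase of $Q$ between the two states.
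\end{proposition}

\section{Fast convergence of renormalisations}

\noindent We now show that $Q$ is controlled by its own increments, which forces it to be very small. We write $Q_n$ for its value at level $n$.

\subsection{A priori bounds}
By (D1), $B\asymp y_-$ whenever $r_+$ is one of the $q_j$, and $A\asymp y_+$ whenever $r_-$ is. Both hold at every level. Similarly $B'\asymp B$ in a step of type II.

Along a run of type I, the inequality $\pL\ge\pR$ says that $B/y_-$ increases. Since $A=y_++(B/y_--1)y_-$, either $A\le y_+$, or $A$ increases until the end of the run, where $A\asymp y_+$. Let $M\ge2$ bound the partial quotients under consideration. Then
\begin{equation}\label{shape}
\begin{gathered}
y_0\le CMy_+\ \text{ along runs of type I},\\
y_+/y_0,\ A/y_0\in[c/M,1-c]\ \text{ at even levels.}
\end{gathered}
\end{equation}

At an even level, $|z|:=\max(|z_-|,|z_+|,|z_0|)$ is bounded, and admissible values of $\tau$ are $O(\log M)$. We claim that
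\begin{equation}\label{Gbound}
|G_*|\le M^C|z|^2 .
\end{equation}
The lower bound follows from (P2). For the upper bound, take $\tau=0$ if $|z|$ is less than a small constant. Otherwise take any admissible $\tau$ and use $\Psi_p(v)\le C(1+|v|)$ for $p\le1-c$.

The heights of the two towers have a ratio at most $C^M$, so $|Q^0|\le CM$. Thus $|Q_n|\le M^C$ at even levels.

\subsection{Bounding $Q$ by its increments}

\begin{proposition}\label{coer}
Let $n$ and $L$ be even, with $10\le L\le\sqrt N$. Suppose that $a_j\le M$ for $|j-n|\le4L+1$, where $2\le M\le CN^2$. Put $\cE=Q_{n+4L}-Q_{n-4L}$. Then
$$|Q_n|\le(ML)^C(\cE+\lambda^L),$$
and at the levels $n-L,\dots,n$ we have $\sup_{I_\pm}|Z_{r_\pm}|\le(ML)^C(\sqrt\cE+\lambda^L)$.
\end{proposition}

\begin{proof}
Write $\eta$ for any quantity of the form $(ML)^C(\sqrt\cE+\lambda^L)$, and call \emph{small} anything of modulus at most $\eta$. By the a priori bounds, we may assume that $\eta$ is less than any prescribed negative power of $ML$. We propagate the minimiser of $G$ backwards from level $n+4L$. All the remainders are then at most $\cE$. In particular all the numbers $s$ are small.

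\head{Step 1: runs of type I} For $j$ odd, all the states from level $j$ to level $j+1$ have the same gauge $t_j$. Tildes refer to this gauge.

In the last step of this run, $y_1-y_0\asymp y_+$ and $\tilde D'=s-\tilde z_+$. Applying (P2) to the remainder gives
$$\frac{y_1-y_0}{y_1}\cdot\frac{w_+}{w_0}\cdot\Big|e^{s-z_+}-\frac1{w_+}\Big|\le\sqrt{2\cE}.$$
We have $w_+/w_0\ge y_+/y_0$, and $z_+=z(q_j)$ is bounded. By \eqref{shape}, $\tilde z(q_j)$ is small.

At level $j+1$, the differences $\tilde z_0-\tilde z_-$ and $\tilde z_0-\tilde z_+$ are the numbers $s$ of the previous and of the next step. So $\tilde z$ is small at $q_{j+1}$ and at $q_{j+1}+q_j$. Going back through the run, it is small at $q_{j-1}+iq_j$ for all $1\le i\le a_{j+1}+1$.

Now consider the step of type II which ends at level $j$. Its remainder is also computed in the gauge $t_j$, and $(r_-,r_0,r_1)=(q_{j-1},q_j,q_j+q_{j-1})$. Since $z_0,z_1$ are bounded and $\tilde z_0,\tilde z_1$ are small, we have $w_0\asymp w_1\asymp1$, and hence $w_-\asymp1$. Therefore $\tilde y_1-\tilde y_0\asymp\tilde y_-$. Also $1-\tilde y_-/\tilde y_0\ge c/M$ by \eqref{shape}, because $A/y_0$ increases along a run of type II.

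Suppose that $v=\tilde D'=s-\tilde z_-$ is positive. For $\hat p>p$ one has $\KL(p|\hat p)\ge(\hat p-p)^2/(2(1-p))$. By (P1), the bracket in $\mathfrak r$ is at least
$$\int_{1-\tilde y_-/\tilde y_0}^{1-\tilde y_-/\tilde y_1}\frac{p\,v^2}{2(1-p)^2}\,dp\ge\frac{cv^2}M .$$
We conclude that $\tilde z(q_{j-1})\ge-\eta$.

Put $\zeta_i=(e^{z(q_i)}-1)/y(q_i)$. We have shown that
$$\zeta_{j-1}\ge t_j-\eta/y(q_{j-1}),\qquad|\zeta_{j+1}-t_j|\le\eta/y(q_{j+1}).$$
By (D3) the numbers $y(q_i)$ grow exponentially, while $y(q_i)\zeta_i$ is bounded. Summing the resulting inequalities $\zeta_i\ge\zeta_{i+2}-\eta/y(q_i)$, we get $z(q_i)\ge-\eta$ for even $i$ with $|i-n|\le3L$. The twin statement is $z(q_i)\le\eta$.

Hence $z(q_{j+1})$ and $t_j\,y(q_{j+1})$ are small. It follows that $z$ itself is small at $q_j$ and at $q_{j-1}+iq_j$ for $1\le i\le a_{j+1}+1$.

\head{Step 2: runs of type II} Number the states of such a run $k=0,\dots,a$, and let $\tau_k$ be the value of $\tau$ at state $k$. By Step 1, $z_-$ is small, and so are the first value of $z_+$ and the last value of $z_0$. At state $k$ we have $z_0-z_+=\tau_k+s$. Hence $\sum_k\tau_k$ is small. To prove that each $\tau_k$ is small, it suffices to show that either all $\tau_k\le\eta$ or all $\tau_k\ge-\eta$.

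At state $k$, put $P_k=B/y_0$ and $\gamma_k=A/y_0$. Put $x_k=1/w_+-1$, computed in the gauge of $\tau_k$. Then
\begin{equation}\label{Px}
\tilde P_k:=P_k(1+x_k)=1-(1-P_k)e^{\tau_k}\in(0,1).
\end{equation}
In the step from $k$ to $k+1$ we have $\pR=P_{k+1}/\gamma_{k+1}\le\pL=P_k$. So $P_k$ decreases, while $\gamma_k$ increases. By the a priori bounds,
$$P_0\ge c,\qquad P_{k+1}\ge cP_k,\qquad\gamma_k\ge c/M,\qquad1-P_k\ge c/M .$$

In the gauge of $\tau_{k+1}$ we have $\tilde p_{\mathrm R}=\pR w_-/w_0=\pR(1+\gamma_kx_{k+1})$. By invariance, and since $\pL e^\beta=\tilde P_k$ and $D=\tau_k+s-z_-$,
$$\tilde p_{\mathrm R}e^{\tilde\beta-\tilde D}=\pR(1+x_k)e^{-D}=\pR\Big(1+\frac{x_k}{1-\tilde P_k}\Big)e^{z_--s}.$$
This number is less than $1$. Applying (P2) to the second term of $\mathfrak r$ gives
\begin{equation}\label{rec}
\pR\,\Big|\gamma_kx_{k+1}-\frac{x_k}{1-\tilde P_k}\Big|\le\eta .
\end{equation}

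Let $k_*$ be the first index with $P_k\le1/(4M)$, or $k_*=a$ if there is none. Choose $\epsilon=\pm1$ so that $\epsilon x_{k_*}\ge0$.

For $k<k_*$ we have $\pR\ge c/M$. Then \eqref{rec} says that $x_k=(1-\tilde P_k)\gamma_kx_{k+1}$ up to a small error, with a factor in $(0,1)$. By backward induction, $\epsilon x_k\ge-\eta$ for $k\le k_*$.

For $k\ge k_*$, put $v_k=P_kx_k/\gamma_k$. Then \eqref{rec} says that
$$v_{k+1}=\frac{\pR}{P_k(1-\tilde P_k)}\,v_k$$
up to a small error. The factor is positive. It is at most $1+1/M$ whenever $|v_k|\le1/(4M)$, since then $\tilde P_k\le1/(2M)$. There are at most $M$ steps, so forward induction gives $\epsilon v_k\ge-\eta$.

Thus $\epsilon P_kx_k\ge-\eta$ for all $k$. By \eqref{Px}, $\epsilon\tau_k\le\eta$ for all $k$, as required. So $z_-$, $z_+$, $z_0$ and $D$ are small at every state between the levels $n-2L$ and $n+2L$.

\head{Step 3: the tower measures} Sum \eqref{incr} between these two levels and use \eqref{Gbound}. We get $\sum(E^f+E^g)\le\eta^2$, and so each $E$ is at most $\eta^2$.

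By Lemma \ref{entropy}, $X(Y-\bar Y)\ge-E$. Either $X$ and $Y-\bar Y$ have the same sign, or one of them has modulus at most $\sqrt E$. In both cases
\begin{equation}\label{XY}
|X|,\ |Y|\le|X+Y|+2|\bar Y|+\sqrt E\qquad\text{on }I .
\end{equation}
Here $X+Y$ is the new function $W$ on $I$. Up to an additive constant $\bar Y$ or $D'$, each old value of $W_\pm$ is a value of $X$, of $Y$, or of the new $W$ on the other interval.

For each state, let $\Omega$ be the maximum of $|W_\pm|$ over those points of $\bar I_\pm$ which are endpoints of floors of the towers of level $n+2L$. By \eqref{XY}, $\Omega\le\Omega'+\eta$ at each step. At level $n+2L$ we have $\Omega=|D|$. Hence $\Omega$ is always small.

At levels up to $n$, the gaps between these points have tower measure $O(\lambda^L)$, by (D3). So $W_\pm$ is small at the levels $n-L,\dots,n$. By \eqref{ZW}, so is $Z_{r_\pm}$.

\head{Step 4: the value of $Q_n$} Put $k=n-L$. With the notation of Lemma \ref{mix}, the height at level $n$ is
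$$h_n(\xi)=\sum_re^{S_r\varphi(\xi)}h_k(R^r\xi),$$
where $r$ runs over the times of visit to $J_k$ before the return of $\xi$ to $J_n$. Each $\delta S_r\varphi(\xi)$ is a sum of $O(ML)$ return sums of levels between $k$ and $n$. By Step 3 and Lemma \ref{err}, it is small. So we may use the weights of $f$ in the formula for $h_n^g$, at the cost of a small relative error.

Both $h_k^f$ and $h_k^g$ have variation at most $C$ times their mean for $m^f$ on $J_k$. We apply Lemma \ref{mix} to them, for the system induced by $f$ on $J_k$. This shows that
$$\delta\log h_n-\log\frac{\int_{J_k}h^g_k\,dm^f}{\int_{J_k}h^f_k\,dm^f}$$
is small on $J_n$.

The measure $\delta\mu_-+\delta\mu_+$ has total mass zero, so we may subtract this constant in the definition of $Q^0$. By Lemma \ref{conc}, the integrand is then a small step function with at most $d$ jumps on each interval, minus $W_\pm$, plus a negligible function. Since $W_\pm$ is small, $|Q^0|\le\eta^2$. Together with \eqref{Gbound}, this finishes the proof.
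\end{proof}

\begin{proposition}\label{decay}
There is $\gamma>0$ such that $\sup_{I_\pm}|\delta S_{r_\pm}\varphi|\le C\exp(-cn^\gamma)$ at every level $n$.
\end{proposition}

\begin{proof}
For $M=L^4$, Proposition \ref{coer} reads $|Q_n|\le L^{C_1}(\cE+\lambda^L)$. Put $\gamma=1/(C_1+3)$ and let $L$ be an even integer closest to $N^\gamma$. For $1\le i\le N/(20L)$, put $F_i=Q_{N+8iL}-Q_{N-8iL}$. This sequence is non-decreasing and bounded by $N^C$.

Suppose that $a_j\le L^4$ whenever $|j-N|$ lies between $8iL-1$ and $8(i+1)L+1$. Applying Proposition \ref{coer} at $n=N\pm(8i+4)L$ gives $F_i\le L^{C_1}(F_{i+1}-F_i+2\lambda^L)$. Hence
$$F_i\le\big(1-\tfrac12L^{-C_1}\big)F_{i+1}+2\lambda^L .$$
The assumption on $\alpha$ implies that only $O(N/L^2)$ indices $j\le2N$ have $a_j>L^4$. So this inequality holds for at least $cN/L$ values of $i$. Since $N/L^{C_1+1}\asymp L^2$, we obtain $F_1\le N^C\lambda^L$.

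We apply Proposition \ref{coer} once more, with $n=N$ and $M=CN^2$. Together with Lemma \ref{err}, it gives the claim at the levels $N-1$ and $N$.
\end{proof}

\subsection{Proof of the first part of the Main Theorem}\label{end}
The conclusion of Proposition \ref{decay} also holds for $K=0$, by Lemma \ref{err}. Any Birkhoff sum $S_k\,\delta\varphi(0)$ decomposes into return sums, with at most $a_{n+1}+1$ of them at level $n$, each evaluated on $\bar I_\pm$. Since $a_n=O(n^2)$, these Birkhoff sums are bounded.

The Gottschalk--Hedlund theorem \cite{GH} states that, over a minimal homeomorphism, a continuous function whose Birkhoff sums are bounded along one orbit is a continuous coboundary. So $\delta\varphi=u\circ R-u$ with $u$ continuous. The measure $e^um^f$ then satisfies \eqref{conf} for $\varphi^g$. By the uniqueness in Lemma \ref{mix}, it is proportional to $m^g$. Therefore the conjugacy has a continuous positive derivative. \qed

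\section{Comments and open problems}

\subsection{Dynamics of the renormalisation operator}
The construction of Section 3 needs only infinitely many good levels. It therefore applies to periodic combinatorics. Take all partial quotients equal to a large integer, and take a rational $\boldsymbol\xi$ having one good level. Since $q_n$ is periodic modulo any integer, there are then infinitely many good levels, and we obtain singular conjugacies. So the smallness assumption in the rigidity theorem of \cite{GGY} can be neither removed nor made independent of the combinatorial bounds.

Ghazouani and Khanin also conjectured that renormalisation is hyperbolic on its attractor \cite[Conjecture 2]{GK}. We do not decide this question. With two dominant breaks, however, the level sets of the decorated rotation number cannot be the stable manifolds, as they are for one break \cite{KY}.

\begin{question}
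With exactly one dominant break, does the second variation of $Q$ define an invariant cone field which makes the attractor hyperbolic? With two, does the attractor contain elliptic periodic points?
\end{question}

\subsection{Arithmetic and regularity}
Already for one break, $\mathcal C^1$-rigidity fails for some irrational rotation numbers \cite{KKabs}, and for typical ones it cannot be improved to $\mathcal C^{1+\epsilon}$ \cite{Kocic}. We have not tried to optimise the condition on $\alpha$, nor the rate in Proposition \ref{decay}.

\begin{question}
With at most one dominant break and $\alpha$ of bounded type, is the conjugacy always of class $\mathcal C^{1+\epsilon}$ for some $\epsilon>0$?
\end{question}

\end{document}
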